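\documentclass[12pt]{article}

\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cls}[1]{\ensuremath{\mathsf{#1}}}
\newcommand{\Pol}{\cls{P}}
\newcommand{\NP}{\cls{NP}}
\newcommand{\FP}{\cls{FP}}
\newcommand{\E}{\cls{E}}
\newcommand{\EXP}{\cls{EXP}}
\newcommand{\prMA}{\cls{prMA}}
\newcommand{\prAM}{\cls{prAM}}
\newcommand{\prBPP}{\cls{prBPP}}
\newcommand{\prQCMA}{\cls{prQCMA}}
\newcommand{\APEPP}{\cls{APEPP}}
\newcommand{\Avoid}{\cls{Avoid}}
\newcommand{\GapMax}{\cls{GapMax}}
\newcommand{\QGapMax}{\cls{QGapMax}}
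\newcommand{\HS}{\cls{Hitting\ Sets\ for\ Circuit\ Classes}}
\newcommand{\Img}{\mathrm{Img}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\est}{\mathrm{est}}
\newcommand{\seed}{\mathrm{seed}}
\newcommand{\TT}{\mathrm{TT}}
\newcommand{\bits}{\{0,1\}}

\title{\bf A Hybrid Argument for Range Avoidance\\
and the Complexity of Derandomising\\ Merlin--Arthur Games}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Range Avoidance Problem asks for a string outside the range of a given
Boolean circuit with more outputs than inputs. It is complete for the class
$\APEPP$ of explicit construction problems, and solving it is enough to remove
the randomness from Merlin--Arthur games. We prove the converse: a
deterministic polynomial-time algorithm with an oracle for promise-$\cls{MA}$
solves every instance. Earlier algorithms for all instances needed a stronger
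oracle. With a promise-$\cls{MA}$ oracle, hard truth tables were known to be
constructible on infinitely many lengths, with one bit of advice
(Ren--Williams, 2026).

The algorithm resembles the hybrid-and-coding proof of the
Schwartz--Zippel Lemma by Atserias and Tzameret. It shows that circuit lower
bounds are \emph{necessary}, at full strength, for derandomising
Merlin--Arthur games with an $\NP$ oracle: $\prMA\subseteq\Pol^{\NP}$ holds if
and only if some language in $\E^{\NP}$ needs circuits of size more than
$2^n/n$ for all large $n$. It also determines the complexity of $\APEPP$:
range avoidance, finding hitting sets for classes of algebraic circuits, and
promise-$\cls{MA}$ are all equivalent under $\Pol^{\NP}$-reductions. The
argument relativises and extends to quantum circuits. Unlike that of Ren and
Williams, our algorithm is not single-valued: its output is always correct,
but may depend on the oracle's answers outside the promise.
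\end{abstract}

\newpage
\tableofcontents
\newpage

\section{Introduction}

This paper is about the following total search problem and its relation to
the derandomisation of Merlin--Arthur games.
\begin{quote}
$\Avoid$: \emph{Given a Boolean circuit $C:\bits^n\to\bits^m$ with $m>n$,
find a string $y\in\bits^m$ outside the range $\Img(C)$.}
\end{quote}
The problem was isolated in~\cite{KKMP21,Kor21}, and the name \emph{Range
Avoidance} is from~\cite{RSW22}. The principle that makes it total, the dual
weak pigeonhole principle, has a longer history in bounded
arithmetic~\cite{PWW88,Jer04}.

Korten~\cite{Kor21} showed that the construction of hard truth tables,
pseudorandom generators, rigid matrices and Ramsey graphs all reduce to
$\Avoid$. A pseudorandom generator can replace Arthur's coins in a
Merlin--Arthur game. So an algorithm for $\Avoid$, together with an $\NP$
oracle, solves every problem in the promise class $\prMA$. We show that the
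reduction can be reversed.

\begin{theorem}[Range Avoidance with a Merlin--Arthur Oracle]\label{thm:intro}
There is a deterministic polynomial-time algorithm that solves $\Avoid$ on
every input, given an oracle for a promise problem in $\prMA$. Its output is
correct however the oracle answers the queries that violate the promise.
\end{theorem}

\noindent\textit{Organisation of the introduction.}
Section~\ref{sec:quest} states the question that Theorem~\ref{thm:intro}
settles and reviews the earlier work on it. Section~\ref{sec:new} explains
the algorithm, and ends with an idealised version of the whole proof, which
can be read on its own. Section~\ref{sec:apps} lists the consequences.

\subsection{The Quest for a Converse to Hardness versus Randomness}
\label{sec:quest}

Suppose that some language in $\E^{\NP}$ needs circuits of size
$2^{\Omega(n)}$ \emph{almost everywhere}, that is, for all large $n$. Then
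the generators of Nisan--Wigderson and Impagliazzo--Wigderson~\cite{NW94,IW97}
give $\prMA\subseteq\Pol^{\NP}$. A long line of work asks whether
derandomisation can be had at a lower price than such lower bounds. In the
present setting the question is this:
\begin{quote}
\emph{Does $\prMA\subseteq\Pol^{\NP}$ imply that $\E^{\NP}$ needs circuits of
exponential size almost everywhere?}
\end{quote}
We answer it in the affirmative. The corresponding question without the $\NP$
oracle, whether $\prBPP=\cls{prP}$ implies such a lower bound for $\E$,
remains open.

\bigskip
\noindent\textbf{Background on earlier converses.}
The known results have a weaker conclusion or a stronger hypothesis.
Impagliazzo, Kabanets and Wigderson~\cite{IKW02} derived superpolynomial lower
bounds for $\cls{NEXP}$ from nondeterministic simulations of $\cls{MA}$.
Chakaravarthy and Roy~\cite{CR11} showed that if $\NP$ has polynomial-size
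circuits then the polynomial hierarchy collapses to $\Pol^{\prMA}$, which
gives fixed-polynomial lower bounds for that class. Williams~\cite{Wil13} and
Chen, Lyu and Williams~\cite{CLW20} derived lower bounds for $\E^{\NP}$, in
the latter case almost everywhere, from fast algorithms for analysing
circuits. Their proofs end by contradicting a nondeterministic time hierarchy
theorem, and do not cover algorithms that use an $\NP$ oracle.

Ayd{\i}nl{\i}o\u{g}lu, Gutfreund, Hitchcock and Kawachi~\cite{AGHK11} obtained
near-maximum lower bounds for $\E^{\NP}$ from the stronger hypothesis
$\prAM\subseteq\Pol^{\NP}$. This is not an equivalence, since lower bounds
against deterministic circuits are not known to derandomise $\prAM$.

The closest work is the recent theorem of Ren and Williams~\cite{RW26}:
exponential time with a $\prMA$ oracle and one bit of advice contains a
language that needs circuits of size $2^n/n$. This gives the implication in
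our question for \emph{infinitely many} $n$. A lower bound of that kind
derandomises $\prMA$ on infinitely many lengths only, so again the circle does
not close.

\bigskip
\noindent\textbf{Algorithms for range avoidance.}
The argument of~\cite{AGHK11} solves $\Avoid$ with a $\prAM$ oracle. Building
on Chen, Hirahara and Ren~\cite{CHR24}, Li~\cite{Li24} gave a single-valued
algorithm in symmetric polynomial time. Korten and Pitassi~\cite{KP24}
reduced $\Avoid$ to the linear ordering principle, which Hirsch and
Volkovich~\cite{HV25} solved with an oracle for $\cls{prSBP}$, a class between
$\prMA$ and $\prAM$. To our knowledge, no algorithm with a $\prMA$ oracle was
known for all instances. No further weakening of the oracle is possible, in
the sense that $\prMA$ reduces back to $\Avoid$ (Theorem~\ref{thm:complete}).

We do not subsume the theorem of~\cite{RW26}. On the correct advice, their
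algorithm asks only queries that satisfy the promise, and so it defines one
language. Ours may ask other queries, and different answers to them may lead
to different solutions. This does no harm to the question above, because any
simulation of $\prMA$ fixes those answers.

\subsection{New Algorithm for Range Avoidance}\label{sec:new}

By a standard transformation we may assume that the given circuit doubles the
length of its input. Call it $f:\bits^n\to\bits^{2n}$, and write $f_0(\sigma)$
and $f_1(\sigma)$ for the two halves of $f(\sigma)$.

\bigskip
\noindent\textit{Towards the algorithm.}
Two natural plans show where the difficulty lies. In the \emph{first attempt}
we fix the bits of $y$ one by one, keeping the density of $\Img(f)$ among the
extensions of the current prefix small. To estimate that density, Arthur draws
a random extension and Merlin supplies a preimage. Arthur moves first here, so
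this is an Arthur--Merlin game.

In the \emph{second attempt} Merlin moves first, by committing to a table of
preimages for all extensions of the prefix. The table is exponentially long,
but he can try to compress it with $f$ itself. An $n$-bit \emph{seed} $\sigma$
describes a binary tree in which the root is labelled $\sigma$ and the
children of a node labelled $\tau$ are labelled $f_0(\tau)$ and $f_1(\tau)$.
The leaves hold the table. This is the tree of Goldreich, Goldwasser and
Micali~\cite{GGM86}, as used in~\cite{Jer04,Kor21,Li24,KP24}. The trouble is
that Arthur cannot check that \emph{all} the leaves are right. A
probabilistically checkable proof would let him do so, but such a proof is a
longer table, which has to be compressed in its turn.

\bigskip
\noindent\textit{Our approach.}
Our argument resembles the proof of the Schwartz--Zippel Lemma by Atserias and
Tzameret~\cite{AT25}. They start at a known non-root $\bar a$ of a polynomial
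and move towards a root $\bar c$ through the hybrids
$(c_1,\dots,c_k,a_{k+1},\dots,a_n)$. At the first step where the status
changes, they are on an axis-parallel line where a one-dimensional coding
argument applies.

We give up checking Merlin's table and merely \emph{score} it. Let $M(u)$ be
the largest fraction of the extensions of a prefix $u$ for which a single seed
supplies correct preimages. View a prefix $y_1\cdots y_k$ as the hybrid point
\[
(y_1,\dots,y_k,\tfrac12,\dots,\tfrac12)\in[0,1]^{2n}.
\]
The centre of the cube plays the part of the known non-root: its value is at
most $2^{-n}$, simply because few strings have preimages. The corners in
$\Img(f)$ play the part of the roots: their value is $1$. We walk from the
centre towards a corner along axis-parallel lines, and apply a coding argument
on the first line where the value is forced to rise. In~\cite{AT25} that line
yields a short code for a given string. Here it yields a string that has no
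short code.

\begin{center}
\fboxsep=6pt
\fbox{\begin{minipage}{0.92\textwidth}
\setlength{\parindent}{1.5em}
\noindent\textbf{The algorithm, with exact values.}
Start at the empty prefix. At a prefix $u$, compare $M(u)$ with $M(u0)$ and
$M(u1)$. If one of the two extensions has value at most $M(u)$, move to it.
If this succeeds $2n$ times, we reach a string $y$ with $M(y)\le 2^{-n}<1$,
so $y\notin\Img(f)$.

Otherwise we stop at a prefix $u$ such that both $M(u0)$ and $M(u1)$ exceed
$M(u)$. Let $\sigma_0$ and $\sigma_1$ be best seeds for $u0$ and $u1$. Then:
\begin{quote}
\emph{The concatenation $\sigma_0\sigma_1$ is outside the range of $f$.}
\end{quote}
Indeed, if $f(\sigma)=\sigma_0\sigma_1$, then $\sigma$ is a code for both
seeds, and its tree consists of their two trees side by side. Its score at $u$
is the average of $M(u0)$ and $M(u1)$. This is more than $M(u)$, which is
impossible.

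The walk has $2n$ steps, and the gap between $2^{-n}$ and $1$ is at least
$1/2$. So it is enough to know each value to within $1/\mathrm{poly}(n)$. That
is a Merlin--Arthur task: Merlin sends a seed, and Arthur inspects a few
random leaves.
\end{minipage}}
\end{center}

\noindent\textit{Illustration.}
Let $n=1$, $f(0)=00$ and $f(1)=10$. The prefix $0$ has value $1/2$, attained
only by the seed $0$. The prefix $1$ has value $1/2$, attained only by the
seed $1$. At the empty prefix the two seeds score $1/4$ and $0$. So the walk
stops at once and outputs the pair of best seeds, $01$, which is not in the
range.

\medskip
Two further ingredients have precedents. Searching bit by bit with a promise
oracle, at a small loss for each bit, is familiar from~\cite{CR11,Gol11}. The
hybrids of~\cite{AT25} were combined with approximate counting
in~\cite{CLOW26}, in order to formalise the Schwartz--Zippel Lemma in a weak
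theory. What is new here is the use of the best score of a seed as the
quantity that guides the walk.

\subsection{Applications}\label{sec:apps}

\subsubsection{Circuit Lower Bounds Are Necessary}

Applied to the circuit that maps descriptions of small circuits to their truth
tables, Theorem~\ref{thm:intro} answers the question of
Section~\ref{sec:quest}.

\begin{theorem}[Derandomisation Equals Hardness; see Theorem~\ref{thm:equiv}]
The inclusion $\prMA\subseteq\Pol^{\NP}$ holds if and only if some language in
$\E^{\NP}$ needs circuits of size more than $2^n/n$ for all large $n$.
\end{theorem}

In particular, if $\prMA$ can be simulated in $\Pol^{\NP}$ by any means, then
it can be simulated with a pseudorandom generator. The equivalence holds for
every $\NP$-hard oracle in place of $\NP$. There is also a lower bound of
order $2^n/n$ against quantum circuits, with $\prQCMA$ in place of $\prMA$
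(Theorem~\ref{thm:quantum}).

\subsubsection{The Complexity of Explicit Constructions}

The class $\APEPP$ consists of the search problems that reduce to $\Avoid$.
Atserias and Tzameret proved that finding hitting sets for classes of
algebraic circuits is complete for it. We can now say how hard these problems
are.

\begin{theorem}[Complexity of $\APEPP$; informal, see Theorem~\ref{thm:complete}]
Range avoidance, finding hitting sets for classes of algebraic circuits, and
the complete problem of $\prMA$ are equivalent under polynomial-time
reductions with an $\NP$ oracle.
\end{theorem}

The combination of a guess with a random test inside one query is essential.
With separate oracles for $\NP$ and $\prBPP$, a black-box algorithm for
$\Avoid$ needs exponential time (Proposition~\ref{prop:tight}).

\section{Preliminaries}

\subsection{Promise Problems and Oracles}

A \emph{promise problem} is a pair $(Y,N)$ of disjoint sets of strings. A
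\emph{completion} of it is a language that contains $Y$ and is disjoint from
$N$. An oracle algorithm solves a problem \emph{with oracle $(Y,N)$} if it is
correct with every completion. We write $\prMA\subseteq\Pol^B$ if every
problem in $\prMA$ has a completion in $\Pol^B$. As usual, $\E^B$ and $\EXP^B$
denote deterministic time $2^{O(n)}$ and $2^{\mathrm{poly}(n)}$ with oracle
$B$.

\paragraph{Merlin--Arthur games.}
The problem $(Y,N)$ is in $\prMA$ if there is a randomised polynomial-time
verifier such that, on inputs in $Y$, some witness is accepted with
probability at least $2/3$ and, on inputs in $N$, every witness is accepted
with probability at most $1/3$. The class $\prQCMA$ is defined in the same
way with a quantum verifier. The witness is still a classical string.

\paragraph{The oracle.}
For a randomised circuit $D$ with input $w$ and one output bit, let
$\val(D)=\max_w\Pr[D(w)=1]$.
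\begin{quote}
$\GapMax$: \emph{Given $D$, and integers $0\le j<k$ in unary, answer YES if
$\val(D)\ge (j+1)/k$ and NO if $\val(D)\le j/k$.}
\end{quote}
This problem is in $\prMA$. Merlin sends $w$, and Arthur runs $D(w)$
independently $O(k^2)$ times and compares the frequency of acceptance with
$(j+\frac12)/k$. It is complete for $\prMA$, by taking $j=1$ and $k=3$. Taking
$D$ deterministic, $j=0$ and $k=1$ shows that every completion of $\GapMax$ is
$\NP$-hard. The same problem for quantum circuits $D$ is called $\QGapMax$. It
is in $\prQCMA$ by the same protocol.

\subsection{Circuits, Truth Tables and Generators}

Boolean circuits have gates of fan-in two, and their size is the number of
gates. Quantum circuits use a fixed finite universal set of gates on at most
three qubits, which includes the NOT and Toffoli gates. They have classical
inputs, ancillas set to $0$, and measured outputs.

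We use two known results about Boolean circuits. Frandsen and
Miltersen~\cite{FM05} describe circuits with $n$ inputs and at most $s$ gates
by efficiently decodable strings of $(s+1)(\log_2(n+s)+O(1))$ bits. For
$s=\lfloor 2^n/n\rfloor$ and large $n$ this is less than $2^n$, which gives
the following.

\begin{lemma}[\cite{FM05}; cf.~\cite{CHR24}]\label{lem:tt}
For all large $n$ one can construct in time $2^{O(n)}$ a circuit
$\TT_n:\bits^{2^n-1}\to\bits^{2^n}$ whose range contains the truth table of
every circuit with $n$ inputs and size at most $2^n/n$.
\end{lemma}

A list of $s$-bit strings is \emph{$s$-pseudorandom} if, for every circuit
with $s$ inputs and size at most $s$, the fraction of the list that it accepts
is within $1/s$ of the fraction of $\bits^s$ that it accepts.

\begin{theorem}[\cite{IW97}; cf.~\cite{KvM02}]\label{thm:iw}
For every $\varepsilon>0$ there are a constant $c$ and a polynomial-time
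algorithm with the following property. For all large $s$, given $1^s$ and the
truth table of a function of $\ell=\lceil c\log_2 s\rceil$ variables with no
circuit of size $2^{\varepsilon\ell}$, it outputs an $s$-pseudorandom list.
\end{theorem}

\section{Range Avoidance with a Merlin--Arthur Oracle}\label{sec:main}

\subsection{Notation and the Value of a Prefix}

It costs little to let the given circuit be randomised or quantum, so we treat
all cases together.

\begin{definition}
A \emph{decoder} is a deterministic, randomised or quantum circuit $f$ with an
input in $\bits^n$ and an output in $\bits^{2n}$, where $n\ge1$. For
$0<\alpha\le1$, let
\[
\Img_\alpha(f):=\{y\in\bits^{2n}:\ \Pr[f(x)=y]\ge\alpha
\text{ for some }x\in\bits^n\}.
\]
\end{definition}

If $f$ is deterministic, then $\Img_\alpha(f)=\Img(f)$ for every $\alpha$.
Different calls to $f$ always use fresh randomness or fresh ancillas. A
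\emph{seed} is a string in $\bits^n$, and a \emph{prefix} is a binary string
of length at most $2n$. The empty prefix is denoted by $\lambda$, and
juxtaposition denotes concatenation.

\begin{definition}\label{def:test}
For a prefix $u$ and a se$\sigma$, the test $T(u,\sigma)$ runs as follows.
\begin{enumerate}\itemsep=0pt
\item If $|u|=2n$, call $f(\sigma)$ and accept if and only if the result is $u$.
\item If $|u|<2n$, call $f(\sigma)$ and split the result into two seeds
$\sigma_0\sigma_1$. Draw an independent uniform bit $b$ and continue with
$T(ub,\sigma_b)$.
\end{enumerate}
The \emph{score} $p(u,\sigma)$ is the probability that $T(u,\sigma)$ accepts.
The \emph{value} of $u$ is $M(u):=\max_\sigma p(u,\sigma)$.
\end{definition}

The test makes at most $2n+1$ calls to $f$. So a circuit for it, with $\sigma$
as input, can be built from $f$ and $u$ in polynomial time. The first lemma
gives the values at the two ends of the walk.

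\begin{lemma}[Centre and Corners]\label{lem:ends}
We have $M(\lambda)\le 2^{-n}$. If $y\in\Img_\alpha(f)$, then
$M(y)\ge\alpha$.
\end{lemma}

\begin{proof}
The second statement is immediate from case~1 of Definition~\ref{def:test}.
For the first, fix a seed $\sigma$. The bits drawn by $T(\lambda,\sigma)$ form
a uniformly distributed string $y\in\bits^{2n}$. Conditioned on $y$ and on the
last seed $x$, the test accepts with probability $\Pr[f(x)=y]$. This is at most
$\sum_{x'}\Pr[f(x')=y]$, which does not depend on $x$. Hence
\[
p(\lambda,\sigma)\le 2^{-2n}\sum_{y\in\bits^{2n}}\ \sum_{x'\in\bits^n}
\Pr[f(x')=y]=2^{-2n}\cdot 2^n .\qedhere
\]
\end{proof}

\subsection{Coding on a Line: the One-Dimensional Case}

As hybrid points, the prefixes $u0$ and $u1$ are the ends of an axis-parallel
segment with midpoint $u$. If a pair of seeds for the two ends has a short
code, then the value at the midpoint is at least their average score, up to
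the error of the decoder.

\begin{lemma}[Coding Lemma]\label{lem:line}
Let $u$ be a prefix with $|u|<2n$, let $0\le\eta<1$, and let
$\sigma_0,\sigma_1$ be seeds with $\sigma_0\sigma_1\in\Img_{1-\eta}(f)$. Then
\[
M(u)\ \ge\ \frac{p(u0,\sigma_0)+p(u1,\sigma_1)}{2}-\eta .
\]
\end{lemma}

\begin{proof}
Choose $\sigma$ with $\Pr[f(\sigma)=\sigma_0\sigma_1]\ge1-\eta$. Condition on
the event that the first call in $T(u,\sigma)$ returns $\sigma_0\sigma_1$. The
rest of the test is then $T(ub,\sigma_b)$ for a uniform bit $b$, and it accepts
with probability $a:=\frac12(p(u0,\sigma_0)+p(u1,\sigma_1))$. Since $a\le1$,
we get $M(u)\ge p(u,\sigma)\ge(1-\eta)a\ge a-\eta$.
\end{proof}

\subsection{Estimating Values and Extracting Seeds}

For the rest of this section, \emph{the oracle} is an arbitrary completion of
$\GapMax$, or of $\QGapMax$ if $f$ is quantum.

\begin{lemma}[Estimation Lemma]\label{lem:est}
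Given $f$, a prefix $u$ and an integer $k\ge1$ in unary, one can compute in
deterministic polynomial time with the oracle a rational number $\est(u)$ and
a seed $\seed(u)$ such that, for $\delta=1/k$,
\[
|\est(u)-M(u)|<\delta\qquad\text{and}\qquad
p(u,\seed(u))\ge M(u)-2n\delta .
\]
\end{lemma}

\begin{proof}
We first estimate $\val(D)$ for an arbitrary circuit $D$. Ask the queries
$(D,j,k)$ for $j=0,\dots,k-1$. Let $i$ be one more than the largest $j$ that is
answered YES, and let $i=0$ if there is no such $j$. We claim that
\begin{equation}\label{eq:est}
|\val(D)-i\delta|<\delta .
\end{equation}
If $i>0$, the query with $j=i-1$ was answered YES. So it is not a NO instance,
and $\val(D)>(i-1)\delta$. This inequality is trivial if $i=0$. If $i<k$, the
query with $j=i$ was answered NO. So it is not a YES instance, and
$\val(D)<(i+1)\delta$. This inequality is trivial if $i=k$. That proves
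\eqref{eq:est}, and we made no assumption on the answers outside the promise.

For a string $\tau$ of length at most $n$, let $M(u;\tau)$ be the maximum of
$p(u,\sigma)$ over the seeds $\sigma$ that begin with $\tau$. This is
$\val(D)$ for the circuit $D$ that runs $T(u,\tau w)$ on input
$w\in\bits^{n-|\tau|}$. So we can estimate it with error less than $\delta$.
The estimate for the empty $\tau$ is $\est(u)$.

To find the seed, start with the empty $\tau$. While $|\tau|<n$, estimate
$M(u;\tau0)$ and $M(u;\tau1)$, and append the bit with the larger estimate,
taking $0$ in case of a tie. Since $M(u;\tau)$ is the larger of these two
quantities, each step lowers $M(u;\tau)$ by less than $2\delta$. After $n$
steps $\tau$ is a seed with $p(u,\tau)=M(u;\tau)\ge M(u)-2n\delta$.
\end{proof}

\subsection{The Hybrid Argument and its Correctness}

Fix the parameters
\begin{equation}\label{eq:params}
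\gamma:=\frac1{8n},\qquad \eta:=\frac1{16n},\qquad \delta:=\frac1{64n^2}.
\end{equation}
Since $2n+2\le4n$, they satisfy
\begin{equation}\label{eq:slack}
(2n+2)\delta\le\gamma-\eta .
\end{equation}

\paragraph{The walk.}
Given a decoder $f$, the algorithm uses Lemma~\ref{lem:est} with $k=64n^2$, and
proceeds as follows.
\begin{enumerate}\itemsep=0pt
\item Set $u:=\lambda$ and $\mu:=\est(\lambda)$.
\item While $|u|<2n$, compute $\mu_0:=\est(u0)$ and $\mu_1:=\est(u1)$, and do
the following:
\begin{enumerate}\itemsep=0pt
\item if $\mu_b\le\mu+\gamma$ for some bit $b$, take the first such $b$ and set
$u:=ub$ and $\mu:=\mu_b$;
\item otherwise output $\seed(u0)\,\seed(u1)$ and halt.
\end{enumerate}
\item Output $u$.
\end{enumerate}
The algorithm is deterministic, runs in polynomial time, and outputs a string
of length $2n$.

\paragraph{Correctness of the walk.}
Each of the two ways to halt gives a solution.

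\begin{lemma}\label{lem:walk}
The output of the walk is outside $\Img_{1-\eta}(f)$.
\end{lemma}

\begin{proof}
At all times $\mu$ is the estimate of the current prefix $u$, so
$|\mu-M(u)|<\delta$.

Suppose that the walk halts in step~2(b), and write $\sigma_b=\seed(ub)$. For
both bits $b$ we have $\mu_b>\mu+\gamma$, and therefore
\begin{align*}
p(ub,\sigma_b)&\ge M(ub)-2n\delta\\
&>\mu_b-(2n+1)\delta\\
&>\mu+\gamma-(2n+1)\delta\\
&>M(u)+\gamma-(2n+2)\delta\ \ge\ M(u)+\eta .
\end{align*}
The first, second and fourth inequalities come from Lemma~\ref{lem:est}, and
the last from~\eqref{eq:slack}. If $\sigma_0\sigma_1$ were in
$\Img_{1-\eta}(f)$, then Lemma~\ref{lem:line} would give $M(u)>M(u)$. So it is
not.

Suppose that the walk halts in step~3. Each of its $2n$ moves raised $\mu$ by
at most $\gamma$. By Lemmas~\ref{lem:est} and~\ref{lem:ends},
\[
M(u)<\mu+\delta\le\est(\lambda)+2n\gamma+\delta
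<2^{-n}+\tfrac14+2\delta\le\tfrac{25}{32}<1-\eta .
\]
By Lemma~\ref{lem:ends} again, $u\notin\Img_{1-\eta}(f)$.
\end{proof}

\begin{theorem}[Avoiding the Range of a Decoder]\label{thm:decoder}
Given a deterministic or randomised decoder $f$, a string outside
$\Img_{2/3}(f)$ can be found in deterministic polynomial time with oracle
$\GapMax$. The same holds for quantum decoders with oracle $\QGapMax$.
\end{theorem}

\begin{proof}
Let $f'$ run $f$ independently $O(\log(2n))$ times on the same input, and
output the bitwise majority of the results. If $\Pr[f(x)=y]\ge2/3$, then by
Hoeffding's inequality more than half of the runs return $y$ with probability
at least $1-\eta$. So $\Img_{2/3}(f)\subseteq\Img_{1-\eta}(f')$. Apply
Lemma~\ref{lem:walk} to $f'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:intro}]
Let $C$ be an instance of $\Avoid$. We may assume that it has $n\ge1$ inputs,
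since otherwise the problem is trivial. Lemma~\ref{lem:ampl} of the Appendix
turns $C$ into a deterministic decoder $f$. Theorem~\ref{thm:decoder} finds a
string outside $\Img(f)$. Lemma~\ref{lem:ampl} turns that string into one
outside $\Img(C)$ with the help of $\NP$ queries, which every completion of
$\GapMax$ can answer.
\end{proof}

\begin{remark}
The proof never looks inside $C$. So Theorem~\ref{thm:intro} holds for
circuits with oracle gates, given $\GapMax$ for circuits with the same gates.
In particular, there is no oracle relative to which
$\prMA\subseteq\Pol^{\NP}$ and $\EXP^{\NP}$ has polynomial-size circuits. This
weaker statement also follows by combining~\cite{AGHK11} with the fact that
Arthur--Merlin games reduce to Merlin--Arthur games when $\NP$ has
polynomial-size circuits~\cite{AKSS95}.
\end{remark}

\section{Circuit Lower Bounds and Derandomisation}

\subsection{Boolean Circuits}

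We first record the standard way in which a generator removes Arthur's coins.

\begin{lemma}\label{lem:derand}
An instance $(D,j,k)$ of $\GapMax$ can be answered with one $\NP$ query, given
an $s$-pseudorandom list for some $s$ that is at least $3k$ and at least the
length of the description of $D$.
\end{lemma}

\begin{proof}
Ask whether there is a $w$ such that $D(w)$ accepts for at least a
$(j+\frac12)/k$ fraction of the strings in the list, when these are used as its
random bits. For each fixed $w$, this fraction is within
$1/s<1/(2k)$ of $\Pr[D(w)=1]$. So the answer is right whenever the promise
holds.
\end{proof}

\begin{theorem}[Derandomisation Equals Hardness]\label{thm:equiv}
Let $B$ be any language with $\NP\subseteq\Pol^B$. The following are
equivalent:
\begin{enumerate}\itemsep=0pt
\item $\prMA\subseteq\Pol^B$;
\item $\Avoid$ can be solved in $\FP^B$;
\item some language in $\E^B$ needs circuits of size more than $2^n/n$ for all
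large $n$;
\item for some $\varepsilon>0$, some language in $\E^B$ needs circuits of size
more than $2^{\varepsilon n}$ for all large $n$;
\item for all large $s$, an $s$-pseudorandom list can be computed from $1^s$ in
$\FP^B$.
\end{enumerate}
\end{theorem}

The new implication is the one from (1) to (2). The others are known;
see~\cite{IW97,Kor21}.

\begin{proof}
Assume (1), and fix a completion of $\GapMax$ in $\Pol^B$. Running the
algorithm of Theorem~\ref{thm:intro} with this completion proves (2).

Assume (2), and fix an $\FP^B$ algorithm for $\Avoid$. For large $n$, let the
truth table of $L$ on length $n$ be the output of this algorithm on the circuit
$\TT_n$ of Lemma~\ref{lem:tt}. Let $L$ be empty on the remaining lengths. Then
$L$ is in $\E^B$, and it satisfies (3). Statement (3) implies (4) with
$\varepsilon=1/2$.

Assume (4). The truth table of the hard language on length
$\lceil c\log_2s\rceil$ can be computed in time polynomial in $s$ with oracle
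$B$. So Theorem~\ref{thm:iw} gives (5). Finally, (5) implies (1) by
Lemma~\ref{lem:derand}, the completeness of $\GapMax$, and the assumption
$\NP\subseteq\Pol^B$.
\end{proof}

Taking $B=\cls{SAT}$ answers the question of Section~\ref{sec:quest}. Taking
$B$ to be a completion of $\GapMax$ makes (1) true, and gives an unconditional
lower bound that holds almost everywhere and uses no advice.

\begin{corollary}\label{cor:uncond}
For every completion $B$ of $\GapMax$, some language in $\E^B$ needs circuits
of size more than $2^n/n$ for all large $n$.
\end{corollary}

The machine in Corollary~\ref{cor:uncond} is the same for all $B$, but the
language may not be. We leave open whether one language works for all
completions. Since the reductions run in polynomial time in both directions,
the equivalence also scales to slower simulations. For example:

\begin{corollary}
Every problem in $\prMA$ has a completion that is decidable in
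quasi-polynomial time with an $\NP$ oracle if and only if some language in
$\EXP^{\NP}$ needs circuits of size more than $2^n/n$ for all large $n$.
\end{corollary}

\begin{proof}
Given the simulation, Theorem~\ref{thm:intro} solves $\Avoid$ on $\TT_n$ in
time $2^{\mathrm{poly}(n)}$ with an $\NP$ oracle. Given the hard language, its
truth table on length $O(\log s)$ can be computed in time
$2^{\mathrm{poly}(\log s)}$ with an $\NP$ oracle, and Theorem~\ref{thm:iw} and
Lemma~\ref{lem:derand} apply.
\end{proof}

\subsection{Quantum Circuits}

A quantum circuit \emph{computes} a Boolean function if it outputs the right
bit with probability at least $2/3$ on every input. Most descriptions of
quantum circuits need not compute any function, and we have no way to
recognise those that do. This causes no difficulty, because
Lemma~\ref{lem:ends} holds for arbitrary output distributions.

\begin{theorem}[Lower Bounds for Quantum Circuits]\label{thm:quantum}
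There is a constant $\beta>0$ such that, for every completion $B$ of
$\QGapMax$, some language in $\E^B$ needs quantum circuits with more than
$\beta 2^n/n$ gates for all large $n$.
\end{theorem}

\begin{proof}
A quantum circuit with $n$ inputs and at most $s$ gates involves $O(n+s)$
qubits, so it has a description of $O(s\log(n+s))$ bits. Choose $\beta$ so
that, for $s=\lfloor\beta2^n/n\rfloor$ and large $n$, the descriptions can be
padded to length $2^{n-1}$.

Define a quantum decoder $f:\bits^{2^{n-1}}\to\bits^{2^n}$ as follows. Given a
description, it runs the described circuit $O(n)$ times on each of the $2^n$
inputs, and outputs the list of majority answers. Invalid descriptions stand
for a fixed trivial circuit. A universal circuit can perform these runs
exactly, by moving the operands of each gate into place with controlled swaps.
So $f$ can be built in time $2^{O(n)}$.

If the described circuit computes a function, then by Hoeffding's inequality
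and the union bound, $f$ outputs its truth table with probability at least
$2/3$. Theorem~\ref{thm:decoder} finds a string outside $\Img_{2/3}(f)$ in
time $2^{O(n)}$ with oracle $B$. Take this string as the truth table of the
language on length $n$.
\end{proof}

\section{Complexity of Explicit Constructions}

\subsection{Completeness}

We recall the hitting set problem of~\cite{AT25}. Here $|q|$ is the length of
$q$ in binary, and algebraic circuits have integer constants.
\begin{quote}
$\HS$: \emph{The input consists of $n,d,s,q,r,m$ in unary, with $q\ge2nd$ and
$r>m+n|q|$, and of a Boolean circuit that maps $\bits^m$ to algebraic circuits
with $n$ variables, syntactic individual degree at most $d$ and representation
size at most $s$. Find at most $r$ points of $\{0,\dots,q-1\}^n$ such that
every non-zero polynomial in this family is non-zero at one of them.}
\end{quote}
Atserias and Tzameret proved that this problem and $\Avoid$ reduce to each
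other in polynomial time with an $\NP$ oracle. Below, a reduction to a search
problem must be correct whichever solutions it receives, and a reduction from a
promise problem must be correct on the inputs that satisfy the promise.

\begin{theorem}[Complexity of $\APEPP$]\label{thm:complete}
The problems $\Avoid$, $\GapMax$ and $\HS$ are equivalent under deterministic
polynomial-time Turing reductions with an $\NP$ oracle.
\end{theorem}

\begin{proof}
By the result just quoted, it suffices to compare the first two problems.
Theorem~\ref{thm:intro} reduces $\Avoid$ to $\GapMax$. In the other direction,
which is due to Korten~\cite{Kor21}, let $(D,j,k)$ be given. Choose a large
$s$, polynomial in the input length, as in Lemma~\ref{lem:derand}. Let
$\ell=\lceil c\log_2s\rceil$, where $c$ is given by Theorem~\ref{thm:iw} for
$\varepsilon=1/2$. Any solution of $\Avoid$ on $\TT_\ell$ is a truth table with
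no circuit of size $2^{\ell/2}$. Theorem~\ref{thm:iw} turns it into an
$s$-pseudorandom list, and Lemma~\ref{lem:derand} finishes with one $\NP$
query.
\end{proof}

It follows that every problem in $\APEPP$ can be solved in deterministic
polynomial time with a $\prMA$ oracle, on all inputs. It also follows that the
class $\Pol^{\prMA}$ of~\cite{CR11} consists exactly of the languages that can
be decided in polynomial time with oracles for $\NP$ and $\Avoid$.

\subsection{Guessing and Sampling Cannot Be Separated}

Our algorithm uses $f$ as a black box, and its queries take a maximum of
acceptance probabilities. We show that it is not enough to have the two
operations in separate oracles.

Let $f:\bits^n\to\bits^{2n}$ be an unknown function. A \emph{separated
algorithm of cost $t$} is deterministic and asks at most $t$ questions,
adaptively, each of one of two kinds.
\begin{description}\itemsep=0pt
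\item[Guessing.] The question is a family of partial functions, each defined on
at most $t$ points. The answer says whether $f$ extends one of them.
\item[Sampling.] The question is a probability distribution on decision trees
of depth at most $t$ that query $f$. The answer is any number within $1/t$ of
the probability of acceptance.
\end{description}
These are the black-box forms of queries to $\NP$ and to $\prBPP$. The proof
below is the adversary argument of Wilson~\cite{Wil85}, combined with the
standard device of freezing the points that are queried often.

\begin{proposition}\label{prop:tight}
If a separated algorithm of cost $t\ge1$ outputs a string outside $\Img(f)$ for
every $f$ and all valid answers, then $2t^6\ge2^n$.
\end{proposition}

\begin{proof}
Suppose that $2t^6<2^n$. The adversary maintains a partial function $\rho$,
initially empty. Let $\hat\rho$ be its extension by the default value
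$0^{2n}$.

On a guessing question, if some member of the family is consistent with
$\rho$, the adversary adds that member to $\rho$ and answers YES. Otherwise it
answers NO. On a sampling question, it answers with the exact probability of
acceptance on $\hat\rho$. Then it fixes, at their values under $\hat\rho$, all
the points that are queried with probability at least $1/(2t^4)$ on
$\hat\rho$. There are at most $2t^5$ of these, since the expected number of
queries is at most $t$.

When the algorithm outputs $y$, the domain of $\rho$ has at most $2t^6<2^n$
points. The adversary maps one further point to $y$, and lets $f$ be the
extension of the result by the default value. Then $y\in\Img(f)$.

It remains to check that the answers are valid for $f$. This is clear for the
guessing questions, because $f$ extends every earlier $\rho$. Consider a
sampling question, answered according to $g=\hat\rho$. The functions $f$ and
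$g$ differ only at points that were set by a later guessing question or in the
last step. There are at most $t^2+1\le2t^2$ of them, and each is queried on $g$
with probability less than $1/(2t^4)$. A tree behaves in the same way on $f$
and on $g$ unless it queries such a point on $g$. So the two probabilities of
acceptance differ by at most $1/t^2\le1/t$. The algorithm therefore fails on
$f$, a contradiction.
\end{proof}

\appendix

\section{Amplification for Range Avoidance}

The reduction to length-doubling circuits is well known. It goes back
to~\cite{PWW88}, and versions of it appear in~\cite{KKMP21,Kor21,AT25}. We give
the proof so that Theorem~\ref{thm:intro} does not depend on any outside
result.

\begin{lemma}\label{lem:ampl}
Given a circuit $C:\bits^n\to\bits^m$ with $m>n\ge1$, one can construct in
polynomial time a circuit $f:\bits^n\to\bits^{2n}$ with the following property.
From any string outside $\Img(f)$, a string outside $\Img(C)$ can be computed
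in polynomial time with an $\NP$ oracle.
\end{lemma}

\begin{proof}
Let $g$ consist of the first $n+1$ output bits of $C$. Define
$h_i:\bits^n\to\bits^{n+i}$ as follows. The map $h_0$ is the identity. If
$h_{i-1}(x)=wv$ with $|w|=n$, then $h_i(x)=g(w)v$. Let $f:=h_n$.

Suppose that $i\ge1$ and that we hold a string outside $\Img(h_i)$. Write it as
$av$ with $|a|=n+1$, and ask the oracle whether $a\in\Img(g)$. If not, then $a$
padded with zeros to length $m$ is outside $\Img(C)$, and we are done.
Otherwise use the oracle to find $w$ with $g(w)=a$. The string $wv$ is outside
$\Img(h_{i-1})$, since $h_{i-1}(x)=wv$ would give $h_i(x)=av$. Continue with
$wv$ and $i-1$.

We start this process at $i=n$. It cannot reach $i=0$, because $h_0$ is onto.
So it stops with a string outside $\Img(C)$.
\end{proof}

\end{document}
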